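# Strichartz estimates without loss on tori, and observability with rough potentials in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\|e^{it\Delta}f\|_{L^p([0,1]\times\mathbb T)}\le C\|f\|_{L^2}$ for some $p>2(d+1)/d$ on every flat torus $\mathbb T$ of dimension $d\ge2$. We also prove that in every dimension, $L^2$-normalized toral eigenfunctions are uniformly bounded in $L^p$ for some $p>2$. With a criterion of Burq and Zhu, this proves the conjecture that Schrödinger groups with bounded real potentials on $\mathbb T^d$ are observable from every space-time set of positive measure.

## 1. Introduction

### Known results

The Schrödinger group on a torus $\mathbb T$ is *observable* from $\Omega\subset\mathbb R\times\mathbb T$ if
$$\|f\|_{L^2(\mathbb T)}\le C\|e^{it(\Delta-V)}f\|_{L^2(\Omega)}\qquad\text{for all }f\in L^2. \tag{1.1}$$

For $\Omega=(0,T)\times\omega$ with $\omega$ open, Burq and Zworski [BZ1] proved (1.1) for smooth $V$ in dimension two, and conjectured it for bounded $V$. It was then proved for $V\in L^2$ when $d=2$ [BBZ], for bounded $V$ when $d=3$ [B3], and for bounded, almost everywhere continuous $V$ in all dimensions [AM]. The problem for bounded $V$, posed in [BBZ] for all $d$, remained open for $d\ge4$.

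Measurable product sets were treated for $d=2$ [BZ2, BuZh], and arbitrary measurable $\Omega$ for $d=1$ [BuZh]. Burq and Zhu conjectured (1.1) for all $d$, all bounded real $V$ and all $\Omega$ of positive measure. They reduced this to the uniform integrability of the functions $|e^{it\Delta}f|^2$ with $\|f\|_2=1$.

That statement is a weak form of Bourgain's conjecture [B1] that
$$\|e^{it\Delta}f\|_{L^p([0,1]\times\mathbb T)}\le C\|f\|_{L^2(\mathbb T)} \tag{1.2}$$
for $p<2(d+2)/d$. For data of frequency at most $N$, Bourgain and Demeter [BD] proved (1.2) with a loss $N^\varepsilon$. For $d=2$ the loss has been reduced to a power of $\log N$ [HK, WX]. For $d=1$, (1.2) is due to Zygmund [Z] for $p=4$ and to Deng, Fan, Guo, Guo and Luo [DFGGL] for $p<6$. To my knowledge, for $d\ge2$ it was not known for any $p>2$.

Similarly, uniform $L^p$ bounds for eigenfunctions hold in dimension two for $p=4$ [Z]. In higher dimensions they were conjectured in [B2] and, to my knowledge, were not known for any $p>2$.

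### New results

**Theorem 1.** For every $d\ge2$ there is $p_d>2(d+1)/d$ such that (1.2) holds for $2\le p\le p_d$ on every flat torus of dimension $d$, rational or not.

**Theorem 2.** For every $n\ge3$ there are $p>2n/(n-1)$ and $C$ such that $\|e\|_p\le C\|e\|_2$ for every Laplace eigenfunction $e$ on every flat $n$-torus with normalized measure.

In particular, the integer paraboloid and the spheres in $\mathbb Z^3$ are $\Lambda(3)$ sets, uniformly in the radius.

**Theorem 3.** Let $d\ge2$ and $\mathbb T^d=\mathbb R^d/2\pi\mathbb Z^d$. For every real $V\in L^{2d+2}(\mathbb T^d)$ and every $\Omega\subset\mathbb R\times\mathbb T^d$ of positive measure, (1.1) holds.

This proves the Burq–Zhu conjecture. By the usual duality, it gives exact controllability in $L^2$ from any subset of $(0,T)\times\mathbb T^d$ of positive measure. It is new even for $V=0$.

We do not reach Bourgain's full range of exponents, and we do not treat complex or time-dependent potentials.

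All three theorems follow from the next one. Fix $d\ge2$ and $\phi\in C^\infty(\mathbb R^d)$ with $A^{-1}\le\nabla^2\phi\le A$, where $A\ge1$.

**Theorem 4.** There are $p>2(d+1)/d$ and $C$, depending only on $d$ and $\phi$, with the following property. Let $S$ be a $\sigma$-separated subset of the unit ball of $\mathbb R^d$, with $\sigma>0$. Let $h:S\to\mathbb R$ satisfy $|h-\phi|\le\sigma^2$, and suppose that the points $(\xi,h(\xi))$ lie in a lattice of $\mathbb R^{d+1}$. Then every function
$$u(x,y)=\sum_{\xi\in S}a_\xi e^{i(x\cdot\xi+yh(\xi))} \tag{1.3}$$
satisfies $\|u\|_p\le C\|u\|_2$ on the torus $\mathbb X$ dual to that lattice, with normalized measure.

### Method

We show by downward induction on $k$ that waves with $k+1$ affinely independent velocities cannot concentrate on the same set. For $k=d$ this comes from the Loomis–Whitney inequality. For $k<d$, the heat flow proof of that inequality has an error, caused by oscillation transverse to the span of the velocities. Such oscillation is the interference of two waves, and their velocities supply one more independent direction. The main difficulty is to sum this error over arbitrarily many scales. Lemma 8 does so by a stopping time argument.

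Heat flow monotonicity and the passage from multilinear to linear estimates go back to [BCT] and [BG]. The orthogonality in Lemma 8 is related to the high-low method [GMW], and its random localization is inspired by [E]. Absorbing a small multiple of the best constant is also the strategy of [DFGGL]. Apart from textbook harmonic analysis, Theorem 4 uses only the refined decoupling theorem of [GIOW].

## 2. Densities and their overlaps

Put $q_0=(d+1)/d$ and $q_c=(d+2)/d$, and let $q_0\le q\le(q_0+q_c)/2$. Thus $1<q<2$. Unless indicated otherwise, constants $c,C>0$ and those implicit in $\lesssim$ depend only on $d$ and $\phi$. They never depend on $q$, $S$, $h$, $\sigma$ or the lattice. Integrals with no indicated measure are over $\mathbb X$.

A *wave* is a function of the form (1.3). Its *spectrum* is $\{\xi:a_\xi\neq0\}$, and its *velocities* are the values of $v=\nabla\phi$ on the spectrum. We have
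$$|v(\xi)-v(\xi')|\le A|\xi-\xi'|,\qquad (v(\xi)-v(\xi'))\cdot(\xi-\xi')\ge A^{-1}|\xi-\xi'|^2. \tag{2.1}$$

A *density on a ball* $B\subset\mathbb R^d$ is a convex combination of functions $|u|^2$, where $u$ is a wave with $\|u\|_2=1$ and velocities in $B$. The densities on $B$ form a compact convex set invariant under translations. Hence this set is preserved by convolution with probability measures. Let
$$\kappa=\sup\{\|F\|_q:\ F\text{ is a density}\}\in[1,\#S].$$

We write $(\eta,\tau)$ for the frequency dual to $(x,y)$, and $D=-i\nabla_x$. By Taylor's formula, (2.1) and the separation of $S$, every nonzero frequency of a density on $B(b,r)$ satisfies
$$|\eta|\ge\sigma,\qquad |\tau-b\cdot\eta|\le C_1r|\eta|. \tag{2.2}$$

Mikhlin multipliers in any linear coordinates, Fourier projections to half-spaces, and the Hardy–Littlewood maximal operator in $x$ are bounded on $L^r(\mathbb X)$ for $1<r<\infty$. By standard transference, the bounds do not depend on the lattice. In view of (2.2), homogeneous symbols may be cut off smoothly near $\eta=0$.

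Call balls $B(c_j,r_j)$, $0\le j\le k$, *$L$-independent* if
$$\Big|\sum_j a_jc_j\Big|\ge L\sum_j|a_j|r_j\qquad\text{for all real }a_j\text{ with }\sum_j a_j=0 .$$
Define
$$\Theta_k(L)=\kappa^{-q}\sup\int\min(F_0,\dots,F_k)^q\in[0,1],$$
where the $F_j$ are densities on $L$-independent balls and an empty supremum is $0$. Then $\Theta_0(L)=1$ and $\Theta_{d+1}(L)=0$.

If $F,X\ge0$ have $L^q$ norm at most $\kappa$, then
$$\int\min(F,X)^q\le\int FX^{q-1}\le2\kappa\Big(\int\min(F,X)^q\Big)^{1/q'}. \tag{2.3}$$
The second inequality follows from $FX^{q-1}\le\max(F,X)\min(F,X)^{q-1}$ and Hölder's inequality.

**Proposition 5.** For $1\le k\le d$, $\gamma>0$ and $L\ge2$,
$$\Theta_k(2)\le C_\gamma\big(L^{-c_\gamma}+L^{2\gamma}\,\Theta_k(L)^{c}\big),$$
where $c_\gamma>0$, and $c$ does not depend on $\gamma$.

**Proposition 6.** For $0\le k\le d$, $L\ge300A^2$, $J\ge1$ and $0<\delta<1$,
$$\Theta_k(L)\lesssim\kappa^{-q}+(q-q_0)+\Big(\delta^{c}+\delta^{-2}(L^{-1}+J^{-c})+\delta^{-3}J\,\Theta_{k+1}(2)^{c}\Big)^{1/2}.$$

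**Proof of Theorem 4.** If the theorem fails, there is a sequence of data with $q\to q_0$ and $\kappa\to\infty$. Let $\bar\Theta_k(L)$ be the upper limit of $\Theta_k(L)$ along this sequence.

Suppose that $\bar\Theta_{k+1}(2)=0$, which is true for $k=d$. In Proposition 6 take $\delta=L^{-1/4}$, pass to the upper limit, and then let $J\to\infty$. This gives $\bar\Theta_k(L)\lesssim L^{-c}$ for all large $L$.

If $k\ge1$, apply Proposition 5 with a sufficiently small fixed $\gamma$, pass to the upper limit, and let $L\to\infty$. We get $\bar\Theta_k(2)=0$, so the induction continues. At $k=0$ we obtain $1\lesssim L^{-c}$ for all large $L$, a contradiction. ∎

## 3. Shrinking the balls: proof of Proposition 5

Consider the graph, over a ball of fixed radius, of a parabolic rescaling of $\phi$. Cover its $O(L^{-2})$-neighbourhood by the usual boxes $\theta$ of dimensions $\sim L^{-1}\times\dots\times L^{-1}\times L^{-2}$. For each $\theta$, tile $\mathbb R^{d+1}$ by translates $T$ of the dual box, with centres $z_T$. Let $\|\cdot\|_\theta$ be the norm whose unit ball is the dual box, and put $\omega_T(z)=(1+\|z-z_T\|_\theta)^{-1}$.

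**Refined decoupling** [GIOW, Theorem 4.2]. *Let $\varepsilon>0$, and let $\varepsilon'\in(0,\varepsilon]$ be sufficiently small. Let $\mathbb W$ be a finite family of tubes. Suppose that $f_T$ has Fourier support in a fixed dilate of $\theta(T)$, and that $|f_T|\le C_N\omega_T^N$ for all $N$. If $M\ge1$ and each point of $Y$ lies in at most $M$ of the dilates $L^{\varepsilon'}T$, $T\in\mathbb W$, then*
$$\int_Y\Big|\sum_{T\in\mathbb W}f_T\Big|^{2q_c}dz\lesssim_{\varepsilon,\varepsilon'} L^\varepsilon M^{q_c-1}\sum_{T\in\mathbb W}|T|. \tag{3.1}$$

In [GIOW] this is stated for packets of comparable norm in one ball of radius $L^2$. The form above follows by dyadic pigeonholing and summing over balls. The constant is uniform over the rescaled graphs, which are uniformly smooth and uniformly convex.

**Lemma 7.** Let $\gamma>0$ and $L\ge2$, and let $F$ be a density on a ball $B$ of radius $r$. There is a convex combination $\tilde F$ of densities on balls of radius $r/L$ centred in $B$ such that
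$$\|(F-C_\gamma L^\gamma\tilde F)_+\|_q\le C_\gamma L^{-c_\gamma}\kappa .$$

*Proof.* Constants in this proof may depend on $\gamma$. By convexity we may assume $F=|u|^2$. The spectrum of $u$ has diameter $O(r_1)$, where $r_1=\min(r,1)$.

Suppose first that $L\le r_1/\sigma$. Cut the spectrum into cubes of diameter $r_1/(AL)$, and write $u=\sum u_\theta$ accordingly. A parabolic rescaling by $r_1$ changes the lattice but preserves mean values, and it puts the frequencies of $u_\theta$ in a box $\theta$ as above. Let $\mu_\theta$ be the probability density proportional to $(1+\|z\|_\theta)^{-d-2}$, and set
$$F_\theta=|u_\theta|^2*\mu_\theta,\qquad \tilde F=\sum_\theta F_\theta,\qquad m_\theta=\|u_\theta\|_2^2+L^{-d}.$$
Then $\tilde F$ has the required form, $\sum m_\theta\lesssim1$, and $\int|u_\theta|^{2q}\le\kappa^qm_\theta^q$. It therefore suffices to prove
$$\int(|u|^2-CL^\gamma\tilde F)_+^q\lesssim L^{-c}\sum_\theta m_\theta^{1-q}\int|u_\theta|^{2q}. \tag{3.2}$$
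We prove (3.2) on $\mathbb R^{d+1}$ for Schwartz functions $u_\theta$, keeping the same numbers $m_\theta$. The periodic case follows by multiplying by $\zeta(z/R)$, where $\hat\zeta\in C_c^\infty$, and letting $R\to\infty$.

Use a Schwartz partition of unity with compact Fourier support, adapted to the tiling, to write $u_\theta=\sum_Tu_T$. Put $a_T=F_\theta(z_T)^{1/2}$. Since $|u_\theta|^2\lesssim F_\theta$ and $F_\theta(z+z')\le(1+\|z'\|_\theta)^{d+2}F_\theta(z)$, we have
$$|u_T|\lesssim_Na_T\omega_T^N,\qquad a_T^2\le\omega_T^{-d-2}F_\theta,\qquad\sum_{\theta(T)=\theta}a_T^{2q}|T|\lesssim\int|u_\theta|^{2q}. \tag{3.3}$$

Sort the tubes into finite classes $\mathbb W_{a,m}$ by the dyadic sizes $a_T\sim a$ and $m_{\theta(T)}\sim m$. There are $O(\log L)$ values of $m$. Let $f_{a,m}$ be the sum of the $u_T$ in a class. Let $M_{a,m}(z)$ count the tubes of that class with $z\in L^{\varepsilon'}T$. By (3.3) and $\sum m_\theta\lesssim1$,
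$$M_{a,m}\,a^2\lesssim L^{C\varepsilon}\tilde F,\qquad M_{a,m}\lesssim L^{C\varepsilon}/m, \tag{3.4}$$
where the $C$ in the exponent depends only on $d$.

Fix $z$. By (3.3), the classes with $M_{a,m}(z)=0$ contribute $O(\tilde F(z)^{1/2})$ in total to $u(z)$. So do the classes with $a\le L^{-d}\tilde F(z)^{1/2}$. By (3.4), only $O(\log^2L)$ classes remain. Thus
$$|u|^2\lesssim\tilde F+(\log L)^4\max\{|f_{a,m}|^2:\ M_{a,m}\ge1\}.$$
If $\varepsilon$ is small in terms of $\gamma$, a class with $|f_{a,m}|^2\le L^{\gamma/2}M_{a,m}a^2$ contributes $O(L^\gamma\tilde F)$ to the right side.

For dyadic $M\ge1$, let $Y$ be the set where $M_{a,m}\sim M$ and $|f_{a,m}|^2>L^{\gamma/2}M_{a,m}a^2$. By (3.1),
$$\int_Y|f_{a,m}|^{2q}\lesssim(L^{\gamma/2}Ma^2)^{q-q_c}\int_Y|f_{a,m}|^{2q_c}\lesssim L^{\varepsilon-\gamma(q_c-q)/2}M^{q-1}a^{2q}\sum_{T\in\mathbb W_{a,m}}|T| .$$
Sum over $M\lesssim L^{C\varepsilon}/m$, and then over $a$ and $m$ using (3.3). Since $q_c-q\ge1/(2d)$, this gives (3.2) for small $\varepsilon$.

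Now suppose that $L>L':=r_1/\sigma$. We take $\tilde F=1$, which is the density of a single exponential. If $L'\le2L^{\gamma/d}$, the spectrum has $O(L^\gamma)$ points, so $F\lesssim L^\gamma$. Otherwise apply the first case with $L'$. Each $u_\theta$ then has $O(1)$ terms, so $\sum F_\theta\lesssim1$, and the error is $O(L^{-c\gamma/d}\kappa)$. ∎

**Proof of Proposition 5.** Let $F_0,\dots,F_k$ be densities on $2$-independent balls $B_j$ of radii $r_j$. Lemma 7 gives
$$\int\min_jF_j^q\lesssim_\gamma L^{-c_\gamma}\kappa^q+L^{2\gamma}\int\min_j\tilde F_j^q .$$
Any balls of radii $r_j/L$ centred in the $B_j$ are $L$-independent, by the triangle inequality.

The middle term of (2.3) is linear in $F$. We may therefore use (2.3) to replace each $\tilde F_j$ in turn by one of the densities of which it is an average. After $k+1$ steps,
$$\kappa^{-q}\int\min_j\tilde F_j^q\lesssim\Theta_k(L)^{(1/q')^{k+1}}.\qquad∎$$

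## 4. Decomposition of a density

Put $\epsilon_0=(10A)^{-2}$. For a unit vector $\nu$, let $\mathcal C_\nu=\{\eta\ne0:|\eta/|\eta|-\nu|\le\epsilon_0\}$. Fix a finite smooth partition of unity $\sum_\nu\chi_\nu=1$ on $\mathbb R^d\setminus\{0\}$, with $\chi_\nu$ homogeneous of degree $0$ and supported in $\mathcal C_\nu$. Set $\chi_\nu(0)=0$.

The letters $s$ and $\ell$ denote powers of $2$. Let $w_s$ be the probability density on $\mathbb R^d$ proportional to $(1+s|x|)^{-d-1}$. It acts by convolution in $x$, and $w_s*w_s\lesssim w_s$.

For each $s$, take a nonnegative partition of unity $\{\rho_Q\}$ on $\mathbb R^d$ made of lattice translates of one rescaled smooth bump. Here $\rho_Q$ is supported in a cube $Q$ of diameter $\epsilon_0^2s$. Write $u_Q=\rho_Q(D)u$. Parseval's identity gives the standard pointwise bound
$$\sum_Q|u_Q|^2\lesssim w_s*|u|^2. \tag{4.1}$$

Fix $\nu$. Call $(Q,Q')$ an *$s$-pair* if $Q-Q'$ meets $\mathcal C_\nu\cap\{s/2\le|\eta|\le2s\}$. Each cube belongs to $O(1)$ such pairs. For $\xi\in Q$ and $\xi'\in Q'$, the direction of $\xi-\xi'$ is within $2\epsilon_0$ of $\nu$. Hence, by (2.1),
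$$|\xi-\xi'|\ge\frac s4,\qquad(v(\xi)-v(\xi'))\cdot e\ge\frac{|\xi-\xi'|}{2A}\quad\text{for every unit vector }e\in\mathcal C_\nu. \tag{4.2}$$
An *$s$-couple* is a pair $(f,g)$ of nonzero waves whose spectra lie in the two cubes of an $s$-pair, in either order.

**Lemma 8.** Let $F$ be a density on $B$, and let $J\ge1$. There is a finite decomposition into trigonometric polynomials
$$\chi_\nu(D)F=G+\sum_sH_s,\qquad\|G\|_q\lesssim J^{-c_0}\kappa,$$
where $c_0>0$ and $H_s$ has frequencies in $s/2\le|\eta|\le2s$. Moreover, there are positive measures $\pi_s$ on the $s$-couples with velocities in $B$ such that
$$w_s*|H_s|\lesssim\int|f||g|\,d\pi_s,\qquad\int|g|^2\,d\pi_s\lesssim w_s*F,\qquad\sum_s\int\|f\|_2^2\,d\pi_s\lesssim J. \tag{4.3}$$

The first two bounds are pointwise. The third is independent of the number of scales.

*Proof.* By convexity assume $F=|u|^2$. Write $\chi=\chi_\nu$.

**Step 1: random localization.** Fix a real even $\psi\in C_c^\infty(B(0,1))$ with $\|\psi\|_{L^2(\mathbb R^d)}=1$. Then $\Psi=\psi*\psi$ is the Fourier transform of a Schwartz probability density.

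We define random normalized waves $u_\ell$ for $\ell=1,\frac12,\frac14,\dots$, starting from $u_1=u$. Given $u_\ell$, put $u^\zeta=\psi(2(D-\zeta)/\ell)u_\ell$. Choose $\zeta\in\mathbb R^d$ with probability density $(2/\ell)^d\|u^\zeta\|_2^2$, and set $u_{\ell/2}=u^\zeta/\|u^\zeta\|_2$.

The spectra are nested, and that of $u_\ell$ has diameter at most $2\ell$. Let $m_\ell$ be the probability measure on $S$ given by the squared moduli of the coefficients of $u_\ell$. Integrating in $\zeta$ gives
$$\mathbb E\,m_\ell=m_1,\qquad\mathbb E\big[\,|u_{\ell/2}|^2\mid u_1,\dots,u_\ell\big]=\Psi(2D/\ell)|u_\ell|^2. \tag{4.4}$$
Thus $\mathbb E|u_\ell|^2$ is the convolution of $F$ with a probability measure under which $\ell|x|$ has uniformly bounded moments of each order. Consequently
$$w_s*\mathbb E|u_\ell|^2\lesssim w_s*F\qquad(s\le4\ell). \tag{4.5}$$

**Step 2: stopping.** Define
$$b_\ell=\sum_{s\le4\ell}\frac s\ell\sum_{s\text{-pairs}}\min\big(m_\ell(Q),m_\ell(Q')\big)\lesssim1.$$
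Let $\ell_*$ be the largest $\ell\le1$ for which either $\sum_{\ell'>\ell}b_{\ell'}\ge J$ or $2\ell<\sigma$. Then $\sum_{\ell>\ell_*}b_\ell\lesssim J$, and the event $\{\ell>\ell_*\}$ is determined by $u_1,\dots,u_\ell$.

Write $\chi=\sum_s\chi^s$ using a smooth dyadic partition of unity, with $\chi^s$ supported in $s/2\le|\eta|\le2s$. Telescoping with (4.4) gives $\chi(D)F=G+\sum_sH_s$, where
$$G=\mathbb E\,\chi(D)|u_{\ell_*}|^2,$$
$$H_s=\sum_{\ell\ge s/4}\mathbb E\Big[\mathbf 1_{\ell>\ell_*}\,\chi^s(D)\big(1-\Psi(2D/\ell)\big)\sum_{s\text{-pairs}}u_{\ell,Q}\,\overline{u_{\ell,Q'}}\Big].$$
Only the scales $\sigma/2\le s\le4$ contribute.

**Step 3: the terms $H_s$.** Since $\Psi(0)=1$, the multiplier in the last formula has kernel $O((s/\ell)w_s)$. Hence
$$w_s*|H_s|\lesssim\sum_{\ell\ge s/4}\frac s\ell\;\mathbb E\Big[\mathbf 1_{\ell>\ell_*}\sum_{s\text{-pairs}}w_s*\big(|u_{\ell,Q}||u_{\ell,Q'}|\big)\Big].$$
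Regard $w_s*$ as an average of translations. In each nonzero translated product, call the factor of smaller $L^2$ norm $f$ and the other $g$. The right side then has the form $\int|f||g|\,d\pi_s$.

The second bound in (4.3) follows from (4.1) and (4.5). The third holds because its left side is at most $\mathbb E\sum_{\ell>\ell_*}b_\ell$.

**Step 4: the term $G$.** Let $\mathcal B$ be the event that $\sum_{\ell>\ell_*}b_\ell\ge J$. Outside $\mathcal B$, the wave $u_{\ell_*}$ is a single exponential and contributes nothing to $G$.

Choose $\xi_*$ in the spectrum of $u_{\ell_*}$ by a fixed rule. Let $\Pi$ be the Fourier projection to the random wedge
$$K=\{(\eta,\tau):\ |\tau-v(\xi_*)\cdot\eta|\le C_2\,\ell_*\,\nu\cdot\eta\}.$$
For a suitable $C_2$, (2.2) gives $G=\mathbb E[\mathbf 1_{\mathcal B}\,\chi(D)\Pi|u_{\ell_*}|^2]$. We claim that, for each fixed $(\eta,\tau)$ with $\eta\in\mathcal C_\nu$,
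$$\mathbb P\big(\mathcal B\text{ and }(\eta,\tau)\in K\big)\lesssim J^{-1}. \tag{4.6}$$

Put $\varrho(\xi)=|\tau-v(\xi)\cdot\eta|/|\eta|$. By (4.2), $\varrho\ge s/(16A)$ throughout at least one cube of each $s$-pair. Therefore
$$b_\ell\lesssim\sum_s\frac s\ell\,m_\ell\{\varrho\ge s/(16A)\}\lesssim\int\frac\varrho\ell\,dm_\ell .$$
If $(\eta,\tau)\in K$, then $\varrho(\xi_*)\le C_2\ell_*$. So $\varrho\le C\ell$ on the spectrum of $u_\ell$ for every $\ell>\ell_*$. On the event in (4.6) we thus have
$$J\lesssim\sum_\ell\int\frac\varrho\ell\,\mathbf 1_{\varrho\le C\ell}\,dm_\ell .$$
Since $\mathbb E\,m_\ell=m_1$, summing a geometric series shows that the right side has expectation $O(1)$. Markov's inequality proves (4.6).

Now consider the linear map $U\mapsto\mathbb E[\mathbf 1_{\mathcal B}\,\chi(D)\Pi U]$ from $L^r(\mathbb P\times\mathbb X)$ to $L^r(\mathbb X)$. For $r=(1+q_0)/2$ its norm is $O(1)$, because $K$ is an intersection of two half-spaces. For $r=2$ its norm is $O(J^{-1/2})$, by Plancherel, Cauchy–Schwarz and (4.6). By interpolation, its norm for $r=q$ is $O(J^{-c_0})$. Apply it to $U=|u_{\ell_*}|^2$, whose $L^q$ norm is at most $\kappa$. ∎

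## 5. Heat flow: proof of Proposition 6

Let $F_0,\dots,F_k$ be densities on $L$-independent balls $B_j=B(c_j,r_j)$, where $L\ge300A^2=3/\epsilon_0$. Put
$$E=\Big\{\sum a_jc_j:\ \sum a_j=0\Big\}\subset\mathbb R^d .$$
Call $\nu$ *transverse* if its orthogonal projection to $E$ has length at most $2\epsilon_0$. When $k=d$, no $\nu$ is transverse.

### 5.1. Transverse couples add a dimension

**Lemma 9.** Let $\nu$ be transverse, and let $(f,g)$ be an $s$-couple for $\nu$ with velocities in $B_j$. Then the velocities of $f$ and of $g$ lie in two balls which, together with the $B_i$ for $i\ne j$, are $2$-independent.

*Proof.* Choose a velocity of each wave, $b$ from $Q$ and $b'$ from $Q'$. Take the balls about $b$ and $b'$ of radius $r'=A\epsilon_0^2s$. Put $w=b-b'$. By (2.1) and (4.2),
$$w\cdot\nu\ge50\epsilon_0|w|,\qquad r'\le\epsilon_0|w|/25\le r_j .$$
For $a\in\mathbb R$ and $e\in E$ we have $|aw+e|\ge\epsilon_0(|a||w|+|e|)$. Indeed, use the triangle inequality if $|e|\ge2|a||w|$, and take the scalar product with $\nu$ otherwise.

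Suppose that $a+a'+\sum_{i\ne j}a_i=0$. Put $a_j=a+a'$ and $e=\sum_ia_ic_i\in E$. Then
$$\Big|ab+a'b'+\sum_{i\ne j}a_ic_i\Big|=|aw+e+a_j(b'-c_j)|\ge\epsilon_0|a||w|+(\epsilon_0L-1)\sum_i|a_i|r_i .$$
Since $|a|+|a'|\le2|a|+|a_j|$, the right side is at least $2(|a|+|a'|)r'+2\sum_{i\ne j}|a_i|r_i$. ∎

### 5.2. The flow

Define
$$Z_j=\frac{\partial_y-c_j\cdot\nabla_x}{r_j\sqrt L},\qquad\nabla=(Z_0,\dots,Z_k,\nabla_x),\qquad\mathcal L=\sum_jZ_j^2+\Delta_x .$$
Write $U_t=e^{t\mathcal L}U$ and $\iint=\int_0^\infty dt\int_{\mathbb X}$. The operator $\mathcal L$ is elliptic. If $U\ge0$ is continuous and nonzero, then $U_t$ is smooth and positive for $t>0$, and it tends to the mean of $U$ as $t\to\infty$.

For such functions $U_i$ and real numbers $\alpha_i$, put $g_i=\nabla\log U_{i,t}$. Integration by parts gives
$$\frac d{dt}\int\prod_iU_{i,t}^{\alpha_i}=\int\prod_iU_{i,t}^{\alpha_i}\Big(\sum_i\alpha_i|g_i|^2-\Big|\sum_i\alpha_ig_i\Big|^2\Big). \tag{5.1}$$

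**Lemma 10.** Put $\beta=1/(2d)$. Let $U,F,W$ be continuous, with $|U|\le W$, $0\le F\le W$ and $F\not\equiv0$. Then
$$\iint W_t^{q-2}|\nabla U_t|^2\lesssim\int W^q, \tag{5.2}$$
$$\iint F_t^\beta W_t^{q-\beta}|\nabla\log F_t|^2\lesssim\int W^q. \tag{5.3}$$

*Proof.* With one factor, (5.1) gives $q(q-1)\iint W_t^{q-2}|\nabla W_t|^2\le\int W^q$. Apply this also to $2W+\operatorname{Re}U$ and $2W+\operatorname{Im}U$, which lie between $W$ and $3W$. This proves (5.2).

With two factors, (5.1) and Young's inequality give
$$\frac d{dt}\int F_t^\beta W_t^{q-\beta}\ge\frac{\beta(1-\beta)}2\int F_t^\beta W_t^{q-\beta}|\nabla\log F_t|^2-C\int W_t^{q-2}|\nabla W_t|^2 .$$
Integrating in $t$ proves (5.3). ∎

Now put $\alpha=q/(k+1)$, which is at least $2\beta$, and $\Phi=\prod_jF_{j,t}^\alpha$. Set
$$\mathcal D=\sum_j\iint\Phi\,|\nabla\log F_{j,t}|^2,\qquad\mathcal E=\sum_j\iint\Phi\,\frac{|Z_jF_{j,t}|^2+|\nabla_xF_{j,t}|^2}{F_{j,t}^2}.$$
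By (5.3) with $W=\sum F_j$, we have $\mathcal D\lesssim\kappa^q$.

Apply (5.1) to $\Phi$. In the component $Z_l$, write $g_{jl}=Z_l\log F_{j,t}$ and use
$$\Big(\sum_{j\ne l}g_{jl}\Big)^2\le k\sum_{j\ne l}g_{jl}^2,\qquad k\alpha-1\le q-q_0 .$$
The remaining terms of the square contain a factor $g_{ll}$. These terms and the components $\nabla_x$ contribute $O(\sqrt{\mathcal D\mathcal E})$, by Cauchy–Schwarz. Since $\int\Phi\to1$ as $t\to\infty$, we obtain
$$\int\min_jF_j^q\le\int\prod_jF_j^\alpha\lesssim1+(q-q_0)\kappa^q+(\kappa^q\mathcal E)^{1/2}. \tag{5.4}$$
It remains to estimate $\mathcal E$.

### 5.3. The small terms

We represent the derivatives occurring in $\mathcal E$ in three ways.

*The derivative $Z_jF_j$.* Put $\tau'=(\tau-c_j\cdot\eta)/r_j$. By (2.2), $|\tau'|\le C_1|\eta|$ on the frequencies of $F_j$. Let $\vartheta\in C_c^\infty(\mathbb R)$ equal $1$ on $[-C_1,C_1]$. Then $\tau'\eta|\eta|^{-2}\vartheta(\tau'/|\eta|)$ is a Mikhlin symbol in the variables $(\eta,\tau')$. Applying it to $F_j$ gives a vector field $U_j$ with
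$$Z_jF_j=L^{-1/2}\operatorname{div}_xU_j,\qquad\|U_j\|_q\lesssim\kappa. \tag{5.5}$$

*Nontransverse $\nu$.* There is a unit vector $e\in E$ with $e\cdot\eta\ge\epsilon_0|\eta|$ on $\mathcal C_\nu$. Write $e=\sum a_ic_i$ with $\sum a_i=0$. Then $\sum|a_i|r_i\le1/L$ and $e\cdot\nabla_x=-\sqrt L\sum a_ir_iZ_i$. Applying the Mikhlin symbol $\eta\chi_\nu(\eta)/(e\cdot\eta)$ to $F_j$ gives a vector field $U_{j\nu}$ with $\nabla_x\chi_\nu(D)F_j=(e\cdot\nabla_x)U_{j\nu}$. Hence
$$|\nabla_x\chi_\nu(D)F_{j,t}|\le L^{-1/2}|\nabla U_{j\nu,t}|,\qquad\|U_{j\nu}\|_q\lesssim\kappa. \tag{5.6}$$

*Transverse $\nu$.* Use Lemma 8 to write $\chi_\nu(D)F_j=G_{j\nu}+\sum_sH_{j\nu s}$.

Let $W$ be the sum of the boundedly many functions
$$F_j,\qquad|U_j|,\qquad|U_{j\nu}|,\qquad J^{c_0}|G_{j\nu}|,\qquad\max_sw_s*F_j,$$
where $s$ ranges over the finitely many scales in Lemma 8. Then $W$ is continuous and $\|W\|_q\lesssim\kappa$. Put
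$$\mathcal R=\{(z,t):\ \min_iF_{i,t}(z)\ge\delta W_t(z)\}.$$

Outside $\mathcal R$ we have $\Phi\le\delta^\beta F_{j,t}^\beta W_t^{q-\beta}$ for every $j$. By (5.3), this region contributes $O(\delta^\beta\kappa^q)$ to $\mathcal E$.

On $\mathcal R$ we have $\Phi F_{j,t}^{-2}\le\delta^{-2}W_t^{q-2}$. Write $F_j=1+\sum_\nu\chi_\nu(D)F_j$, and apply (5.2) to the components of $U_j$ and $U_{j\nu}$ and to $J^{c_0}G_{j\nu}$. With (5.5) and (5.6), this gives
$$\mathcal E\lesssim\kappa^q\big(\delta^\beta+\delta^{-2}(L^{-1}+J^{-2c_0})\big)+\delta^{-2}\sum_j\sum_{\nu\text{ transverse}}I_{j\nu}, \tag{5.7}$$
where
$$I_{j\nu}=\iint\mathbf 1_{\mathcal R}\,W_t^{q-2}\Big|\sum_s\nabla_x(H_{j\nu s})_t\Big|^2 .$$

### 5.4. The interference terms

Fix $j$ and a transverse $\nu$, and write $H_s=H_{j\nu s}$.

On the frequencies of $H_s$, the operator $\nabla_xe^{t\Delta_x/2}$ agrees with convolution by a kernel of size $O(se^{-cts^2}w_s)$. Also, the kernel of $e^{t\Delta_x/2}$ is at most $2^{d/2}$ times that of $e^{t\Delta_x}$. Therefore
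$$|\nabla_x(H_s)_t|\lesssim t^{-1/2}\lambda_s(t)\,(w_s*|H_s|)_t,\qquad\lambda_s(t)=s\sqrt t\,e^{-cts^2}.$$
We have $\sum_s\lambda_s(t)\lesssim1$ and $\int_0^\infty\lambda_s(t)\,dt/t\lesssim1$. By Cauchy–Schwarz in $s$,
$$I_{j\nu}\lesssim\sum_s\ \sup_{t>0}\int\mathbf 1_{\mathcal R}\,W_t^{q-2}\,(w_s*|H_s|)_t^2 . \tag{5.8}$$

Fix $s$ and $t$. To each couple $(f,g)$ associate the densities
$$P=\frac{(|f|^2)_t}{\|f\|_2^2},\qquad R=\frac{(|g|^2)_t}{\|g\|_2^2}.$$
Then $(|f||g|)_t\le\|f\|_2\|g\|_2\sqrt{PR}$. The second bound in (4.3) gives both $\int\|g\|_2^2R\,d\pi_s\lesssim W_t$ and, after taking means, $\int\|g\|_2^2\,d\pi_s\lesssim1$. By Cauchy–Schwarz,
$$\begin{aligned}(w_s*|H_s|)_t^2&\lesssim\int\|g\|_2^2(R+W_t)\,d\pi_s\cdot\int\|f\|_2^2\frac{PR}{R+W_t}\,d\pi_s\\&\lesssim\int\|f\|_2^2\,P\min(R,W_t)\,d\pi_s .\end{aligned}$$

Let $X$ be the minimum of $R$ and the functions $F_{i,t}$ with $i\ne j$. Since $1<q<2$, on $\mathcal R$ we have
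$$W_t^{q-2}\min(R,W_t)\le\min(R,W_t)^{q-1}\le\delta^{-1}X^{q-1}.$$
By Lemma 9, the $k+2$ functions $P$, $R$ and $F_{i,t}$ ($i\ne j$) are densities on $2$-independent balls. Hence (2.3) gives
$$\int PX^{q-1}\le2\kappa^q\,\Theta_{k+1}(2)^{1/q'}.$$
Insert these bounds in (5.8) and use the third bound in (4.3). We get
$$I_{j\nu}\lesssim\delta^{-1}J\,\kappa^q\,\Theta_{k+1}(2)^{1/q'}.$$
Together with (5.4) and (5.7), this proves Proposition 6 and completes the proof of Theorem 4. ∎

## 6. Proofs of Theorems 1–3

**Theorem 1.** The frequency lattice of $\mathbb T$ is $\sigma_0$-separated for some $\sigma_0>0$. For a frequency $k$, write $|k|^2=h_0(k)+e(k)$ with $h_0(k)\in\sigma_0^2\mathbb Z$ and $0\le e(k)<\sigma_0^2$. Apply Theorem 4 with
$$\phi(\xi)=|\xi|^2,\qquad S=\{k/N:|k|\le N\},\qquad h(k/N)=h_0(k)/N^2,\qquad\sigma=\sigma_0/N .$$
After rescaling, we obtain
$$\Big\|\sum_{|k|\le N}b_ke^{i(k\cdot x-th_0(k))}\Big\|_{L^{p_d}([0,1]\times\mathbb T)}\le C_{\mathbb T}\|b\|_{\ell^2},$$
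with $p_d>2(d+1)/d$ depending only on $d$, and $C_{\mathbb T}$ independent of $N$.

Expand $e^{-ite(k)}=\sum_m(-it)^me(k)^m/m!$ and apply this inequality to $b_k=e(k)^m\hat f(k)$. Summing over $m$ costs a factor $e^{\sigma_0^2}$. This proves (1.2) at $p=p_d$ for trigonometric polynomials. Density and Hölder's inequality finish the proof. ∎

**Theorem 2.** We may assume that $e$ is not constant. Rescale so that its frequencies lie on the unit sphere, and split them among $O_n(1)$ small caps. After a rotation, each cap lies in the graph of one fixed function $\phi$ on $\mathbb R^{n-1}$. We take $\phi$ equal to $-\sqrt{1-|\xi|^2}$ near $0$, with Hessian close to the identity everywhere. The rotated and rescaled frequencies still lie in a lattice. Apply Theorem 4 with $d=n-1$ and $h=\phi$ to each cap, and sum. ∎

**Theorem 3.** For a function $a$ on $\mathbb T^{1+d}$, put
$$\|a\|_Y=\sup_{\|f\|_2=1}\|a\,e^{it\Delta}f\|_{L^2(\mathbb T^{1+d})}.$$
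Let $Y_0$ be the closure of the continuous functions in this norm. We use the following result.

**Criterion of Burq and Zhu** [BuZh, Theorem 1.8]. *Let $V\in L^r(\mathbb T^d)\cap Y_0$ be real, where $r>1$ and $r\ge d/2$. Let $a\in Y_0\setminus\{0\}$ be supported in $(-\pi,\pi)\times\mathbb T^d$. Then $\|f\|_2\le C\|a\,e^{it(\Delta-V)}f\|_{L^2((-\pi,\pi)\times\mathbb T^d)}$ for all $f\in L^2(\mathbb T^d)$.*

Theorem 1 with $p=2(d+1)/d$ and Hölder's inequality give $\|a\|_Y\lesssim\|a\|_{L^{2d+2}}$. Continuous functions are dense in $L^{2d+2}$, so $L^{2d+2}(\mathbb T^{1+d})\subset Y_0$.

By translating in time and shrinking $\Omega$, we may assume that $\Omega\subset[-1,1]\times\mathbb T^d$. Then $V$ and $\mathbf 1_\Omega$ belong to $Y_0$, and the criterion gives (1.1). ∎
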